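\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hr}{\hat\varrho}

\begin{document}

\begin{center}
{\Large\bf Dolgopyat type estimates for open billiard flows\\ without pinching}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\it Abstract.}
We prove Dolgopyat type estimates for all open billiard flows in $\R^n$, $n\ge2$, with $C^\infty$ obstacles and for all H\"older potentials. Neither pinching nor regularity of the (un)stable laminations is assumed. The estimates follow from a general criterion for smooth hyperbolic flows, which asks only for an exponential lower bound for the temporal distance on typical cylinders. We also verify this criterion for transitive $C^\infty$ Anosov flows whose strong foliations are not jointly integrable.

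\section{Introduction}

Dolgopyat's estimates \cite{D} control the Ruelle transfer operators of a hyperbolic flow at high frequencies. They give exponential mixing, zero-free strips for zeta functions and power savings in the count of closed orbits. For billiards outside convex obstacles in dimension $n\ge3$ they have been available only under a restriction on the rates of expansion. Here we remove that restriction for smooth obstacles.

Consider finitely many, and at least three, disjoint compact convex bodies $K_i\subset\R^n$, $n\ge2$, whose boundaries have positive definite second fundamental form. Assume the no-eclipse condition
\[
{\rm(H)}\qquad K_l\cap\operatorname{conv}(K_i\cup K_j)=\emptyset\quad\text{for distinct } i,j,l .
\]
The billiard flow $\phi_t$ in the exterior of these bodies is called an {\it open billiard flow}. Its bounded orbits form a weak-mixing basic set $\Lambda$.

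Stoyanov proved Dolgopyat type estimates for such flows in the plane \cite{St1}. In \cite{St3}, the starting point of this paper, he showed that the symplectic form is non-degenerate on tangent vectors to $\Lambda$ at suitable points. Combining this with \cite{St2}, he obtained the estimates in any dimension under a pinching condition (P). Roughly, (P) says that the largest unstable exponent is less than twice the smallest, and it forces the laminations to be $C^1$. Our main result needs no such condition. The terminology is explained in Sect.~2.

\begin{theorem}\label{A}
Suppose that {\rm(H)} holds and the boundaries $\partial K_i$ are $C^\infty$. Then for every real H\"older function $f$ the Ruelle transfer operators related to $f$ are eventually contracting.
\end{theorem}

Exponential mixing of all Gibbs measures and a prime orbit theorem with exponential error term follow; see Corollary~\ref{cor}.

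Code the flow by a subshift of finite type. For a word $w$ let $\Delta[w]$ be the largest temporal distance of a quadrilateral in the cylinder of $w$. For a Gibbs measure $\mu$ consider the non-integrability condition

\medskip
\noindent{\sc (N)}: {\it There are $A,C,c>0$ such that
$\mu\{z:\Delta[z_0\dots z_m]<e^{-Am}\}\le Ce^{-cm}$ for all $m\ge1$.}
\medskip

The constant $A$ may be arbitrarily large, and no comparison with the diameter of the cylinder is required.

\begin{theorem}\label{B}
Let $\phi_t$ be an open billiard flow as in Theorem~\ref{A}, or a $C^\infty$ flow on a weak-mixing basic set. Let $f$ be a real H\"older function. If {\rm(N)} holds for the equilibrium state of $f-P_f\tau$, then the Ruelle transfer operators related to $f$ are eventually contracting.
\end{theorem}

For open billiards we show that $\Delta[w]\ge ce^{-A|w|}$ for {\it every} word $w$ (Proposition~\ref{pos}), so Theorem~\ref{A} follows. The criterion has a second application.

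\begin{theorem}\label{C}
Let $\phi_t$ be a transitive $C^\infty$ Anosov flow on a compact manifold, and suppose that $E^s\oplus E^u$ is not integrable. Then {\rm(N)} holds for every Gibbs measure. Hence the conclusion of Theorem~\ref{B} holds for every real H\"older function $f$.
\end{theorem}

The closest results known to us are the following. Tsujii and Zhang \cite{TZ} proved the estimates for all $C^\infty$ mixing Anosov flows in dimension three. In higher dimensions, Liverani \cite{L} proved exponential mixing of the contact volume for contact Anosov flows, and Butterley and War \cite{BW} treated the SRB measure when $E^s$ is $C^1$. Stoyanov treated Gibbs measures of contact Anosov flows, first under a condition on Pesin sets \cite{St4} and then in general \cite{St5}. In those papers the basic set is the whole manifold, so they do not cover open billiards.

We point out what is not proved. The pinched case in \cite{St3} needs only finite smoothness, and we do not know whether $C^3$ boundaries suffice in Theorem~\ref{A}. Our constants are not effective. Theorem~\ref{C} gives the Bowen--Ruelle conjecture for smooth flows that are not jointly integrable; we do not address whether a topologically mixing Anosov flow can be jointly integrable (cf.\ \cite{Pl}).

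Cancellation at frequency $b$ occurs on words with $\Delta[w]\approx1/|b|$. The difficulty is that, as $w$ grows, $\Delta[w]$ might jump over this value or stay near it for a long time. In Sect.~2 we approximate the temporal distance by a polynomial in the jets of stable and unstable manifolds. Sect.~3 verifies (N) for billiards. In Sect.~4 we find a submanifold of least dimension containing the Cantor set of jets, and show that it has bounded geometry at most times. In Sect.~5 a volume argument shows that large jumps account for only a small part of the decay of a polynomial. Sect.~6 contains the proof of Theorem~\ref{B} and Sect.~7 that of Theorem~\ref{C}.

Several ideas come from earlier work. The use of perpendicular reflections is from \cite{St3}. The cancellation scheme is Dolgopyat's. Running it at a point-dependent scale, with cancellation only at a positive proportion of times, is in the spirit of \cite{TZ,St4}. Journ\'e's lemma was used to prove non-integrability in \cite{TZ}. Replacing smooth maps by semialgebraic ones is the method of Yomdin and Gromov \cite{Y,G}; see \cite{BB} for a recent application to the geometry of iterated discs. For non-concentration results related to Sect.~4 in conformal systems, see \cite{DFSU}.

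\section{Preliminaries}

\subsection{Basic definitions}

We code $\phi_t$ by a mixing subshift of finite type $(\Sigma,\sigma)$. For billiards we use the itinerary of reflections \cite{I}, and otherwise a Markov family on smooth cross-sections \cite{Bo,PP}. Each $z\in\Sigma$ determines a point $p(z)$ of a cross-section, and $p(\sigma z)=\cP p(z)$, where $\cP$ is the hyperbolic section map. Both $\cP$ and the travelling time $\tau$ are $C^\infty$ near $p(z)$, the branch being specified by $z_0z_1$. We write $\tau(z)=\tau(p(z))$.

All words and concatenations are understood to be admissible. We write $z=x.y$, where $x=(z_i)_{i<0}$ is the {\it past} and $y=(z_i)_{i\ge0}\in\Sigma^+$ is the {\it future}. The word formed by the last $t$ letters of $x$ is $x|t$. The set of futures beginning with $w$ is $[w]$, and $z[i,j]=z_i\dots z_j$.

For a function $G$ of two variables, its {\it mixed difference} is
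$G(x,y)-G(x',y)-G(x,y')+G(x',y')$. The {\it temporal distance} is
\[
\Delta(x,x';y,y')=\sum_{k\in\mathbb Z}\big[\tau(\sigma^k(x.y))-\tau(\sigma^k(x'.y))-\tau(\sigma^k(x.y'))+\tau(\sigma^k(x'.y'))\big].
\]
It does not change when a H\"older coboundary is added to $\tau$. Let $\Delta[w]$ be the supremum of $|\Delta(x,x';y,y')|$ over all $x,x'$ and all $y,y'\in[w]$. By shift invariance, the dot may equally be placed anywhere inside $w$. Fix $\vartheta_0<1$ such that $\dist(p(z),p(z'))\le C\vartheta_0^m$ whenever $z[-m,m]=z'[-m,m]$, and such that
\begin{equation}\label{up}
\Delta[uwv]\le\Delta[w]\le C\vartheta_0^{|w|}.
\end{equation}

Let $\cF_\vartheta$ be the space of functions on $\Sigma^+$ for which
\[
|h|_\vartheta=\sup\{\vartheta^{-|w|}|h(y)-h(y')|:y,y'\in[w]\}<\infty,
\]
and put $\|h\|_{\vartheta,b}=\|h\|_\infty+|h|_\vartheta/|b|$. The Ruelle operator is $\cL_gh(y)=\sum_{\sigma y'=y}e^{g(y')}h(y')$. Inside Ruelle operators, $\tau$ denotes a cohomologous H\"older function of the future alone. The number $P_f$ is defined by requiring that $f-P_f\tau$ have zero pressure.

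We call the operators related to $f$ {\it eventually contracting} if the following holds for every $\vartheta$ with $f,\tau\in\cF_\vartheta$. For each $\varepsilon>0$ there are $\rho<1$ and $a_0,C>0$ such that
\[
\|\cL^m_{f-(P_f+a+ib)\tau}h\|_{\vartheta,b}\le C\rho^m|b|^{\varepsilon}\|h\|_{\vartheta,b}
\qquad(|a|\le a_0,\ |b|\ge1/a_0,\ m\ge1).
\]
This is the definition of \cite{St3}, with the symbolic metric used in \cite{St4,St5}. The change is needed because without pinching the one-sided roof function is in general only H\"older.

Gibbs measures always have H\"older potentials. For a Gibbs measure $\mu$, let $\mu_y$ be the conditional law of the past given the future $y$. Under $\mu_y$ the past is generated letter by letter, each admissible letter having probability at least some $p_0>0$. Given $x|t=w$, the rest of the past has law $\mu_{wy}$.

\subsection{Contracting families}

Let $B$ be the closed unit ball of $\R^d$. A {\it contracting family} consists of $C^\infty$ embeddings $F_y:2B\to\R^d$, $y\in\Sigma^+$, depending continuously on $y$ in every $C^r$ norm, such that
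\[
\|DF_y\|\le\theta<1,\qquad\|(DF_y)^{-1}\|\le\Gamma,\qquad|F_y(0)|\le(1-\theta)/2 .
\]
We may assume $\Gamma\ge e$. For a word $w=w_1\dots w_s$ preceding $y$ put
\[
F_w=F_{w_sy}\circ\dots\circ F_{w_1\dots w_sy},\qquad\pi_y(x)=\lim_{t\to\infty}F_{x|t}(0)\in\tfrac12B .
\]
Let $X_y(w)=\{\pi_y(x):x\text{ ends with }w\}$, and let $X_y$ be the whole image of $\pi_y$. We call $F_w(B)$ the {\it cell} of $w$. It has diameter at most $2\theta^s$, and contains the ball of radius $\Gamma^{-s}/2$ about each point of $X_y(w)$. Moreover,
\begin{equation}\label{Fw}
\|DF_w\|_{C^r}\le C_r\theta^{s},\qquad\|(DF_w)^{-1}\|_{C^r}\le C_r\Gamma^{s}.
\end{equation}
This follows from Leibniz' rule by induction on $r$: in the chain rule for $DF_w$, the $j$th factor from the inside has derivatives $O(\theta^j)$.

Interchanging pasts and futures gives contracting families for the reversed shift, with coding maps $\pi'_x(y)$.

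\begin{lemma}\label{rank}
For every $k$ there are a contracting family, a contracting family for the reversed shift, and constants $k_0,C$ with the following property. For each $x^*.y^*\in\Sigma$ there is a polynomial $\Phi$ of degree at most $k_0$, with coefficients bounded by $C$, such that $\Delta(x,x';y,y')$ differs by at most $Ce^{-km}$ from the mixed difference of
\[
(x,y)\mapsto\Phi(\pi_{y^*}(x),\pi'_{x^*}(y)),
\]
whenever $x,x'$ share their last $m\ge1$ letters with $x^*$ and $y,y'$ share their first $m$ letters with $y^*$.
\end{lemma}

\begin{proof}
Lift $\cP$ to the map $(p,t)\mapsto(\cP p,t+\tau(p))$. Its strong unstable manifold through $(p(z),0)$ is the graph over $W^u_{\rm loc}(p(z))$ of the function
\[
p'\mapsto\sum_{i<0}[\tau(\cP^ip')-\tau(\cP^ip(z))].
\]
These graphs are $C^\infty$ and depend continuously on $z$ in every $C^r$ topology \cite{HPS}. Fix $j\ge1$ with $\vartheta_0^j\le e^{-k}$. Let $J(z)$ be the $j$-jet of the graph at $(p(z),0)$, base point included. The lifted map induces a smooth local diffeomorphism $\hat\cP$ of the manifold of $j$-jets modulo translations in $t$, and $\hat\cP J(z)=J(\sigma z)$.

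Let $\hat W(z)$ be the manifold of jets based on $W^s_{\rm loc}(p(z))$. The derivative of $\hat\cP:\hat W(z)\to\hat W(\sigma z)$ at $J(z)$ is block triangular. One diagonal block is $D\cP|E^s$. The others act on symmetric $i$-linear maps $\beta:E^u\to E^s\oplus\R$, $1\le i\le j$, by
\[
\beta\mapsto\mathcal A\circ\beta\circ(D\cP|E^u)^{-1},
\]
where $\mathcal A$ is the derivative of the lifted map on $E^s\oplus\R$. Forward products of the maps $\mathcal A$ are bounded, so all blocks contract exponentially. Hence the derivative contracts in one step for suitable Euclidean norms depending continuously on $z$.

Choose a continuous family of charts $\chi_z:2B\to\hat W(z)$ centred at $J(z)$, with $D\chi_z(0)$ equal to $\rho_0$ times an isometry. Let $z(y)=\sigma^{m_0}(x(y).y)$, where $x(y)$ is a past depending only on $y_0$. For $\rho_0$ small and then $m_0$ large, the maps $F_y=\chi_{z(\sigma y)}^{-1}\circ\hat\cP\circ\chi_{z(y)}$ form a contracting family, and
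\[
\chi_{z(y)}(\pi_y(x))=J(\sigma^{m_0}(x.y)).
\]
Thus for $x$ near $x^*$ the jet $J(x.y^*)$ is a smooth function of $\pi_{y^*}(x)$, with uniform bounds. Strong stable manifolds give the second family in the same way.

We may assume that $m$ is large. Consider the unstable graph through $(p(x.y^*),0)$ and the stable graph through $(p(x^*.y),0)$. Both pass over $p(x.y)$, which is within $C\vartheta_0^m$ of their base points. Their heights there differ by
\[
\sum_{i<0}[\tau(\sigma^i(x.y))-\tau(\sigma^i(x.y^*))]+\sum_{i\ge0}[\tau(\sigma^i(x.y))-\tau(\sigma^i(x^*.y))],
\]
and the mixed difference of this expression is $\Delta$. Replace both graphs by their Taylor polynomials of order $j$. By transversality this changes the difference of heights by $O(\vartheta_0^{jm})$. By the implicit function theorem it becomes a uniformly smooth function of the two jets, hence of $(\pi_{y^*}(x),\pi'_{x^*}(y))$. This point is within $C\theta^m$ of $(\pi_{y^*}(x^*),\pi'_{x^*}(y^*))$, so a Taylor polynomial of high enough degree serves as $\Phi$.
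\end{proof}

\section{Non-integrability of open billiard flows}

In this section $\phi_t$ is an open billiard flow, and $C^2$ boundaries suffice. The orbit with itinerary $z$ is unique. Denote its reflection points by $q_k(z)\in\partial K_{z_k}$, so that $\tau(\sigma^kz)=|q_{k+1}-q_k|$.

For a future $y$ let $\bar y=(\dots,y_2,y_1)$. By uniqueness, the orbit of $\bar y.y$ is its own time reversal. It therefore meets $\partial K_{y_0}$ perpendicularly at $q(y):=q_0(\bar y.y)$.

\begin{proposition}\label{pos}
There are $c,A>0$ such that
\[
\Delta(\bar y,\bar y';y,y')\le-c\,|q(y)-q(y')|^2\qquad\text{whenever }y_0=y_0'.
\]
Moreover, $\Delta[w]\ge ce^{-A|w|}$ for every word $w$.
\end{proposition}

\begin{proof}
Let $(q_k)$ be a bounded orbit with itinerary $z$, and let $e_k$ be the unit vector from $q_k$ towards $q_{k+1}$. The law of reflection reads $e_k-e_{k-1}=2\cos\varphi_k\,\nu(q_k)$, where $\nu$ is the outer unit normal. By (H), $\cos\varphi_k$ is bounded below by a positive constant. Positive curvature gives $\langle\nu(q),q-p\rangle\ge c|p-q|^2$ for $q\in\partial K_i$ and $p\in K_i$.

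Suppose that $p_k\in K_{z_k}$ and $\sum|p_k-q_k|<\infty$. Using $|p_{k+1}-p_k|\ge\langle e_k,p_{k+1}-p_k\rangle$ and summing by parts, we get
\begin{equation}\label{conv}
\sum_k\big(|p_{k+1}-p_k|-|q_{k+1}-q_k|\big)\ge\sum_k2\cos\varphi_k\langle\nu(q_k),q_k-p_k\rangle\ge c|p_0-q_0|^2 .
\end{equation}

Now let $(q_k)$, $(q'_k)$ and $(p_k)$ be the orbits of $\bar y.y$, $\bar y'.y'$ and $\bar y.y'$. Then $q_{-k}=q_k$ and $q'_{-k}=q'_k$, and the orbit of $\bar y'.y$ is $(p_{-k})$. Hence
\[
-\Delta(\bar y,\bar y';y,y')=2\sum_{k\ge0}\big(|p_{-k-1}-p_{-k}|-|q_{k+1}-q_k|\big)+2\sum_{k\ge0}\big(|p_{k+1}-p_k|-|q'_{k+1}-q'_k|\big).
\]
The first term is the left side of \eqref{conv} for the orbit $(q_k)$ and the points $p_{-|k|}$. The second is the same for $(q_k')$ and the points $p_{|k|}$. In both cases the points approach the orbit exponentially fast. Thus $-\Delta\ge c|p_0-q_0|^2+c|p_0-q_0'|^2$, which proves the first assertion.

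Given $w$ of length $m$, choose $y,y'\in[w]$ with $y_m\ne y'_m$. This is possible since there are at least three obstacles. Then $|q_m-q'_m|\ge c$. The two orbits start from $(q(y),\nu(q(y)))$ and $(q(y'),\nu(q(y')))$, and the billiard ball map is Lipschitz on its non-wandering set. Hence $|q(y)-q(y')|\ge ce^{-Am/2}$ for some $A$, and the second assertion follows.
\end{proof}

\section{Gibbs measures and submanifolds}

Fix a contracting family and a Gibbs measure $\mu$. Put $\epsilon=\frac16\log(1/\theta)$. Throughout, $r\ge2$ is an integer so large that $\Gamma\theta^{r/2}\le\theta$. Constants may depend on $r$.

\subsection{Discs and semialgebraic sets}

A {\it disc of size} $\rho\le1/4$ at $p$ is a $C^r$ graph $\{(a,h(a)):|a|<\rho\}$, in orthonormal coordinates centred at $p$, such that
\[
h(0)=0,\qquad Dh(0)=0,\qquad|D^jh|\le\rho^{1-j}\quad(2\le j\le r).
\]
It contains discs of all smaller sizes at $p$. Its image under a diffeomorphism which is $C^r$-bounded together with its inverse contains a disc of size $c\rho$ at the image of $p$.

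Let $M\subset2B$ be an embedded $C^r$ submanifold of dimension $l$, and let $p\in M$. Denote by $\varrho(M,p)$ the largest size of an $l$-dimensional disc at $p$ contained in $M$. Denote by $\hr(M,p)$ the largest size $\rho$ of such a disc which also contains $M\cap B(p,\rho)$. Given $y$ and $x$, we write
\[
M_t=F_{x|t}^{-1}(M),\qquad p_t=F_{x|t}^{-1}(p),
\]
where inverse images are taken in the interior of $2B$.

The {\it complexity} of a semialgebraic set is a bound for the number and the degrees of the polynomials describing it. The next lemma is a form of the regular stratifications of Kurdyka and Paw\l ucki \cite{KP}.

\begin{lemma}\label{SA}
Let $Z\subset2B$ be semialgebraic, of dimension at most $l$ and complexity at most $m$. Then $Z\subset Z'\cup M^1\cup\dots\cup M^{m'}$, where $Z'\subset2B$ is semialgebraic of dimension less than $l$ and complexity at most $m'$, the $M^i\subset Z$ are $l$-dimensional $C^r$ submanifolds (possibly empty), and
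\[
\hr(M^i,p)\ge c\min\{1,\dist(p,Z')\}\qquad(p\in M^i).
\]
Here $m'$ and $c>0$ depend only on $m,d,r$.
\end{lemma}

\begin{proof}
Partition the smooth $l$-dimensional part of $Z$ according to the coordinate projection with the largest Jacobian, and apply cell decomposition \cite{BCR}. Up to a set of lower dimension, $Z$ becomes a union of graphs of $C^{r+1}$ maps $h$ over open subsets $U$ of coordinate $l$-planes, with $|Dh|\le C$.

Fix finitely many directions $v$ whose $j$th powers span the symmetric $j$-tensors for each $j\le r$. Refine the decomposition so that every component of every $\partial_v^jh$, $j\le r+1$, has constant sign on $U$. Let the $M^i$ be these graphs, and let $Z'$ consist of their frontiers and the discarded set. All complexities are bounded in terms of $m,d,r$.

The components of $\partial_v^jh$, $j\le r$, are monotone along segments in $U$ parallel to $v$. The mean value theorem and induction on $j$ therefore give $|D^jh(a)|\le C\dist(a,\partial U)^{1-j}$. Following a shortest segment from $a$ to $\partial U$ and using $|Dh|\le C$, we get $\dist((a,h(a)),Z')\le C\dist(a,\partial U)$. The assertion follows.
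\end{proof}

Consider the following property, for $-1\le l\le d$.

\medskip
\noindent$({\rm A}_l)$: {\it There is $\gamma>0$ such that for each $m$ there is $C$ with
\[
\mu_y\{x:\dist(\pi_y(x),Z)\le\rho\}\le C\rho^\gamma
\]
for all $y$, all $\rho>0$ and all semialgebraic $Z\subset2B$ of dimension at most $l$ and complexity at most $m$.}
\medskip

It is important that $\gamma$ does not depend on $m$. Property $({\rm A}_{-1})$ holds trivially and $({\rm A}_d)$ fails.

\subsection{Bounded geometry at most times}

\begin{lemma}\label{step}
Assume $({\rm A}_{l-1})$. There is $c>0$ such that for all large $L$, all $y$ and all $l$-dimensional $C^r$ submanifolds $M$, the following event has $\mu_y$-measure at most $e^{-cL}$:

\smallskip
\noindent$\mathcal B(M,L)$: some $p\in M$ in the cell of $x|3L$ satisfies $\hr(M,p)\ge e^{-3\epsilon L}$, and $\varrho(M_s,p_s)<e^{-\epsilon L}$ for some $s\in[L,2L]$.
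\end{lemma}

\begin{proof}
Fix $s\in[L,2L]$ and condition on $w=x|s$. We may assume that the cell of $w$ contains a point $p^0\in M$ with $\hr(M,p^0)\ge\rho:=e^{-3\epsilon L}=\theta^{L/2}$. The set $F_w(2B)$ has diameter at most $4\theta^s<\rho$. Inside it, $M$ therefore coincides with the graph of the function $h$ defining the disc at $p^0$. Let $P$ be the Taylor polynomial of $h$ of degree $r-1$, and put $\Psi(a,a')=(a,a'+h(a)-P(a))$.

Let $\epsilon'=\min\{1,\gamma\}\epsilon/(2d)$. Cover $B$ by $Ce^{d\epsilon'L}$ balls $O$ of radius $e^{-\epsilon'L}$. On the concentric open ball $3O$, replace $F_w$ by a Taylor polynomial $\tilde F$ with
\[
\|\tilde F-F_w\|_{C^r(3O)}\le C\theta^{rs}.
\]
By \eqref{Fw} this is possible with a degree independent of $L$.

We have $|D^i(h-P)(a)|\le C\rho^{1-r}|a|^{r-i}$ for $i\le r$. In the coordinates centred at $p^0$, $\tilde F$ has $C^r$ norm $O(\theta^s)$. Hence $e:=\Psi\circ\tilde F-F_w$ satisfies
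\[
\|e\|_{C^r(3O)}\le C\rho^{-r}\theta^{rs}\le C\theta^{rs/2}.
\]
Put $H=F_w^{-1}\circ\Psi\circ\tilde F$. The point $H(q)$ is the value at time one of the solution of
\[
\dot\xi=(DF_w(\xi))^{-1}e(q),\qquad\xi(0)=q .
\]
So by \eqref{Fw}, $H$ is defined on $3O$ and
\[
\|H-{\rm id}\|_{C^r(3O)}\le C\Gamma^s\theta^{rs/2}\le C\theta^s.
\]

The set $Z=3O\cap\tilde F^{-1}(\operatorname{graph}P)$ is semialgebraic of bounded complexity. The diffeomorphism $H$ maps it onto $M_s\cap H(3O)$, which contains $M_s\cap2O$. In particular $\dim Z\le l$. Let $Z'$ be given by Lemma~\ref{SA}. Then every point of $M_s\cap O$ at which $\varrho<e^{-\epsilon L}$ lies within $Ce^{-\epsilon L}$ of $Z'$.

If the event occurs with this $s$, then $p_s$ is such a point for some $O$. It is also within $2\theta^L$ of the image under $\pi_{wy}$ of the remaining past. By $({\rm A}_{l-1})$ the conditional probability is at most $Ce^{d\epsilon'L}e^{-\gamma\epsilon L}\le Ce^{-\gamma\epsilon L/2}$. Summing over $s$ completes the proof.
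\end{proof}

\begin{lemma}\label{LD}
Assume $({\rm A}_{l-1})$ and let $\delta>0$. There are $\rho,\delta',c,C>0$ with the following property. For all $y$, $N$ and all $l$-dimensional $C^r$ submanifolds $M$, there is a set of words $x|2N$ of $\mu_y$-measure at most $Ce^{-cN}$ outside which the following holds. If $p\in M$ lies in the cell of $x|2N$ and $\hr(M,p)\ge e^{-\delta'N}$, then $\hr(M_t,p_t)\ge\rho$ for all but $\delta N$ of the times $t\in[0,N]$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Put $\kappa_0=-\log\hr(M,p)$, and $\kappa_t=-\log\varrho(M_t,p_t)$ for $t\ge1$. For a large constant $C_0$ we have $\kappa_{t+1}\le\kappa_t+C_0$. We claim that
\begin{equation}\label{sheet}
\kappa_s\le k+\epsilon(t-s)\ \text{ for }0\le s\le t\quad\Longrightarrow\quad\hr(M_t,p_t)\ge e^{-k-C_0}.
\end{equation}
Let $q_t\in M_t\cap B(p_t,e^{-k-C_0})$. Its images $q_s\in M_s$ satisfy $|q_s-p_s|\le\theta^{t-s}e^{-k-C_0}$. In particular $q_0$ lies in the disc at $p_0$. Suppose $q_s$ lies in the disc at $p_s$. Then it is joined to $p_s$ in $M_s$ by a path of length at most $2|q_s-p_s|$. The preimage of this path in $M_{s+1}$ is shorter than $e^{-\kappa_{s+1}}$, so it cannot leave the disc at $p_{s+1}$. By induction $q_t$ lies in the disc at $p_t$, which proves \eqref{sheet}.

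For $t\le N$ let $L(t)$ be the largest integer $L\ge0$ such that $\kappa_s>\epsilon L$ for some $s\ge0$ in $[t-L,t]$. By maximality,
\[
\kappa_s\le\epsilon\max\{L(t)+1,t-s\}\qquad(0\le s\le t).
\]
Fix a large $L_0$. If $L(t)<L_0$, then \eqref{sheet} gives $\hr(M_t,p_t)\ge\rho:=e^{-\epsilon L_0-C_0}$. It remains to count the times $t\ge\delta N/2$ with $L=L(t)\ge L_0$.

Suppose first that $2L>t$ for one such $t$. Then $\kappa_s>\epsilon L\ge\epsilon\delta N/4$ for some $s\le t$. For $\delta'\le\epsilon\delta/8$ this forces $s\ge\epsilon\delta N/(8C_0)$. Put $L'=\lceil s/2\rceil\le L$. If $\delta'$ is small, then $\kappa_0\le3\epsilon L'$, so $\mathcal B(M,L')$ occurs. By Lemma~\ref{step}, the union of these events has exponentially small measure.

Suppose next that $2L\le t$. By \eqref{sheet}, $\hr(M_{t-2L},p_{t-2L})\ge e^{-2\epsilon L-C_0}\ge e^{-3\epsilon L}$. Hence $\mathcal B(M_{t-2L},L)$ occurs for the letters of $x$ numbered by the interval $(t-2L,t+L]$. Given the earlier letters, this has probability at most $e^{-cL}$.

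If there are more than $\delta N/3$ times of this kind, Vitali's lemma selects disjoint such intervals in $[0,2N]$ with $\sum L\ge\delta N/27$. For a fixed family of intervals the probability is at most $e^{-c\delta N/27}$. Every interval has length at least $3L_0$, so the number of families is at most $Ce^{\eta N}$, where $\eta\to0$ as $L_0\to\infty$. A large $L_0$ gives the result.
\end{proof}

\subsection{A submanifold of least dimension}

Let $\ell$ be the least $l$ for which $({\rm A}_l)$ fails. It does not depend on $r$.

\begin{proposition}\label{min}
For every $r$ and every letter $a$ there is a future $y^a$ beginning with $a$ such that $X_{y^a}$ lies in an $\ell$-dimensional $C^r$ submanifold.
\end{proposition}

\begin{proof}
It suffices to find one set $X_y(u)$ in such a submanifold. Indeed, we can then take $y^a=vuy$, where $v$ is a connecting word beginning with $a$, and pull the submanifold back by $F_{vu}$. Suppose that there is no such set. We shall deduce $({\rm A}_\ell)$, a contradiction.

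Apply Lemma~\ref{LD} with $l=\ell$, $\delta=1/2$ and smoothness $r+1$. Choose $L_1$ with $2\theta^{L_1}<\rho$. We claim that there is $L_2$ with the following property. For every $y$, every $u$ of length $L_1$, and every $C^{r+1}$ disc of size $\rho$ and dimension $\ell$ centred in the cell of $u$, some word $vu$ with $|v|=L_2$ has a cell disjoint from the disc. Otherwise the Arzel\`a--Ascoli theorem gives, in the limit, a $C^r$ disc containing some $X_y(u)$.

Let $M$ be an $\ell$-dimensional $C^{r+1}$ submanifold. Call a word $u$ {\it exposed} if some $vu$ with $|v|=L_2$ has a cell disjoint from $M$. Suppose that $p\in M$ lies in the cell of $x|2N$ and that $\hr(M_t,p_t)\ge\rho$, where $t\le N$. The part of $M_t$ in the cell of the next $L_1$ letters then lies in one disc. By the claim, $x|(t+L_1)$ is exposed.

After an exposed word, the cell misses $M$ within $L_2$ further steps with conditional probability at least $p_0^{L_2}$. So it is exponentially unlikely that $x|(t+L_1)$ is exposed for $N/2$ values of $t\le N$ while the cell of $x|2N$ still meets $M$. Together with Lemma~\ref{LD}, this gives
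\begin{equation}\label{miss}
\mu_y\{x:\text{the cell of }x|2N\text{ contains some }p\in M\text{ with }\hr(M,p)\ge e^{-\delta'N}\}\le Ce^{-cN},
\end{equation}
with constants independent of $M$ and $y$.

Now let $Z$ be semialgebraic of dimension at most $\ell$, and decompose it by Lemma~\ref{SA}. Suppose that $\dist(\pi_y(x),Z)\le\Gamma^{-2N}/4$. Then the cell of $x|2N$ contains a point of $Z$. Either $\pi_y(x)$ is within $Ce^{-\delta'N}+2\theta^{2N}$ of $Z'$, or the event in \eqref{miss} occurs for one of the $M^i$. By $({\rm A}_{\ell-1})$ and \eqref{miss}, both alternatives have exponentially small measure, with exponents independent of the complexity of $Z$. This is $({\rm A}_\ell)$.
\end{proof}

\section{Oscillation of polynomials}

We keep the notation of Sect.~4 and put $\chi=\frac12\log(1/\theta)$. Let $V$ be the space of real polynomials on $\R^d$ of degree at most $k_0$, with a fixed norm $|\cdot|$, and let $\mathsf v=\dim V$. For a given future $y$, let $\omega_u(T)$ be the oscillation of $T\in V$ on $X_y(u)$. Inequalities between seminorms are meant to hold for all $T\in V$.

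\begin{proposition}\label{osc}
Let $\delta>0$. For every sufficiently large $L$ there are $Q,c>0$ such that the following holds for all large $N$ and all $z$ outside a set of $\mu$-measure $e^{-cN}$. Let $x$ be the past of $z$. There exist a future $y$ beginning with $z[0,N]$, integers $0\le t_0<\dots<t_{i_*}\le N$, seminorms $S_i\le Q|\cdot|$, numbers $d_i\ge0$ and a set $I$ of indices such that, with $u_i=x|(t_i+L)$:
\begin{enumerate}
\item[\rm(a)] each interval of length $s$ in $[0,N]$ contains at least $(s-\delta N)/L$ of the $t_i$ with $i<i_*$;
\item[\rm(b)] $S_{i+1}\le e^{-\chi L}S_i$ and $S_i\le\mathsf v\,e^{d_i}(S_{i+1}+e^{-N}|\cdot|)$;
\item[\rm(c)] $\omega_{uu_i}\le Q\theta^{|u|}S_i$ for every word $u$;
\item[\rm(d)] $\sum_{i\in I}(d_i+L)\le\delta N$, and for $i\notin I$, $i<i_*$, we have $d_i\le Q$ and $S_i\le Q(\omega_{u_i}+e^{-N}|\cdot|)$.
\end{enumerate}
\end{proposition}

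\begin{proof}
The constants are chosen in the following order: a large integer $j_0$; a large $r>2^{j_0}+d/\gamma$, with $\gamma$ from $({\rm A}_{\ell-1})$; a small $\delta_1$; then $\rho$; and finally $L$.

\smallskip
{\it Step 1: the seminorms.} Let $a=z_N$ and $y=z[0,N-1]y^a$. Given $z_N=a$, the law of the word $z[-3N,N-1]$ is within a constant factor of its law under $\mu_{y^a}$. Let $M\supset X_y$ be the pull-back of the submanifold in Proposition~\ref{min}, and put $p=\pi_y(x)$. On the compact set $X_{y^a}$, the function $\hr$ of that submanifold is bounded below. So Lemma~\ref{LD}, applied over $y^a$ with $2N$ in place of $N$, shows that outside an exponentially small set of $z$,
\[
\hr(M_t,p_t)\ge\rho\quad\text{for all but }\delta_1N\text{ times }t\in[0,N].
\]
Let $t_0$ be the first such time, and $t_{i+1}$ the first such time not smaller than $t_i+L$. With $s_i=t_{i+1}-t_i$ we have $\sum(s_i-L)\le\delta_1N$.

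Let $g_i$ be the graph parametrization of the disc of size $\rho$ at $p_{t_i}$. For $T\in V$ put
\[
T_i=T\circ F_{x|t_i}\circ g_i-T(p),\qquad S_i(T)=\|T_i\|_{C^r},\qquad J_i(T)=\max_{|\alpha|\le k}|\partial^\alpha T_i(0)|,
\]
where $1\le k<r$ will be chosen below. For large $L$, the set $F_{x|t_i}^{-1}X_y(u_i)$ lies in this disc, within $\rho/2$ of its centre. This gives (c).

Similarly, the disc at time $t_{i+1}$ is mapped into the disc at time $t_i$. So $T_{i+1}=T_i\circ G_i$, where
\[
G_i(0)=0,\qquad\|G_i\|_{C^r}\le C\theta^{s_i},\qquad\|DG_i(0)^{-1}\|\le\Gamma^{s_i}.
\]
For large $L$ the chain rule yields
\begin{equation}\label{three}
S_{i+1}\le e^{-\chi L}S_i,\qquad S_{i+1}\le J_i+e^{-\chi kL}S_i,\qquad J_i\le\Gamma^{3ks_i}J_{i+1}.
\end{equation}
For the second inequality, split $T_i$ into its Taylor polynomial of degree $k$ and a remainder. After composition with $G_i$ the remainder has $C^r$ norm at most $C\theta^{(k+1)s_i}S_i(T)$. For the third, use $|D^jG_i^{-1}(0)|\le C\Gamma^{(2j-1)s_i}$.

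\smallskip
{\it Step 2: volumes.} Put $\tilde S_i=\max\{S_i,e^{-N}|\cdot|\}$ and $\tilde J_i=\max\{J_i,e^{-N}|\cdot|\}$. These are norms with $\tilde S_{i+1}\le\tilde S_i$ and $\tilde J_i\le\tilde S_i$. They satisfy the last two inequalities in \eqref{three}.

For a norm $S$ let $v(S)=-\log\operatorname{vol}\{S\le1\}$. If $S'\le S$ and $\kappa=\log\max(S/S')$, then
\begin{equation}\label{vol}
\kappa-\log\mathsf v\le v(S)-v(S')\le\mathsf v\kappa .
\end{equation}
The upper bound is clear. For the lower bound, take $T$ with $S(T)=1$ and $S'(T)=e^{-\kappa}$, and the central section of $\{S\le1\}$ parallel to a supporting hyperplane at $T$. The set $\{S'\le1\}$ contains the double cone over this section with vertices $\pm e^\kappa T$, and by Brunn's theorem no parallel section is larger.

Put $d_i=v(\tilde S_i)-v(\tilde S_{i+1})$ and $e_i=v(\tilde S_i)-v(\tilde J_i)$. Both are non-negative, and $d_i$ does not depend on $k$. Property (b) follows from \eqref{three} and \eqref{vol}. Moreover,
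\begin{equation}\label{de}
\sum_id_i\le2\mathsf vN,\qquad d_i\le e_i-e_{i+1}+3\mathsf vks_i\log\Gamma .
\end{equation}

Call $i$ {\it steep} if $d_i\ge\chi kL/2$, and let $n_k$ be the number of steep indices. Summing over the powers of two, we find $\sum_k\chi kLn_k/2\le2\sum_id_i$. So we can choose $k\in\{2,4,\dots,2^{j_0}\}$ with
\begin{equation}\label{pig}
kLn_k\le8\mathsf vN/(\chi j_0).
\end{equation}

If $e_i>\mathsf v\chi kL$, then by \eqref{vol} some $T\ne0$ has $\tilde J_i(T)\le e^{-\chi kL}\tilde S_i(T)$. By \eqref{three}, $\tilde S_{i+1}(T)\le2e^{-\chi kL}\tilde S_i(T)$, and by \eqref{vol} the index $i$ is steep. Thus
\begin{equation}\label{flat}
e_i\le\mathsf v\chi kL\quad\text{if $i$ is not steep.}
\end{equation}

Discard the initial run of steep indices, if there is one, renumber, and let $I$ be the set of remaining steep indices. Every maximal run in $I$ is preceded by a non-steep index. Sum the second inequality in \eqref{de} over the run together with that index, and use \eqref{flat}. Adding over all runs gives
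\[
\sum_{i\in I}d_i\le C_1k(Ln_k+\delta_1N),
\]
where $C_1$ depends only on $\mathsf v,\theta,\Gamma$. By \eqref{pig}, a large $j_0$ and then a small $\delta_1$ give (a) and the first part of (d). For $i\notin I$ the number $d_i$ is bounded by definition.

\smallskip
{\it Step 3: the lower bound for the oscillation.} Let $i\notin I$. By \eqref{flat} and \eqref{vol}, $\tilde S_i\le Q_1\tilde J_i$ for a constant $Q_1$. So for each $T$, either $S_i(T)\le Q_1e^{-N}|T|$ or $S_i(T)\le Q_1J_i(T)$. It suffices to show that $S_i(T)\le Q\,\omega_{u_i}(T)$ in the second case. If $\ell=0$ there is nothing to prove.

Suppose that no such $Q$ exists. Normalize $S_i(T)=1$ and pass to a limit. We obtain a set $Y=X_{y'}(u)$ with $|u|=L$, lying in an $\ell$-dimensional $C^{r-1}$ disc centred at a point of $Y$. We also obtain a $C^{r-1}$ function on this disc which vanishes on $Y$ and has a non-zero $k$-jet at the centre.

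Let $j\le k$ be the least order of a derivative which does not vanish identically on $Y$. Some derivative of order $j-1$ vanishes on $Y$ and has non-zero gradient at a point of $Y$. Hence a set $X_{y'}(u'u)$ lies in a compact part of a $C^{r-k}$ submanifold of dimension $\ell-1$.

By Taylor's formula, this compact part is within $C\eta^{r-k}$ of a union of $C\eta^{-d}$ semialgebraic sets of dimension $\ell-1$ and bounded complexity, for every small $\eta$. By $({\rm A}_{\ell-1})$, the set of pasts ending with $u'u$ has $\mu_{y'}$-measure at most $C\eta^{\gamma(r-k)-d}$. This tends to zero with $\eta$, whereas cylinders have positive measure. The contradiction completes the proof.
\end{proof}

\section{Dolgopyat type estimates}

Let $f,\tau\in\cF_\vartheta$, and let $\mu$ be the equilibrium state of $f-P_f\tau$. Assume (N), with $A\ge1$. Apply Lemma~\ref{rank} with $k\ge20A$. We may use the same $\theta$ and $\Gamma$ for both families. Put $\lambda=\max\{\vartheta,\theta,\vartheta_0^{1/2}\}$, and for $|b|$ large and a non-empty word $w$ set
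\[
E(w)=\lambda^{|w|}+|b|\sup_{u,v}\lambda^{-|u|-|v|}\Delta[uwv].
\]
This is finite by \eqref{up}, and
\begin{equation}\label{E}
E(uwv)\le\lambda^{|u|+|v|}E(w).
\end{equation}
Call $w$ {\it $Q$-good} if $1/Q\le|b|\Delta[w]\le1$ and $E(w)\le Q$.

\subsection{Counting good words}

\begin{proposition}\label{good}
There are $Q,A_1,c>0$ such that the following holds for large $|b|$ and $N=\lceil A_1\log|b|\rceil$. For all $z$ outside a set of $\mu$-measure $e^{-cN}$, at least $cN$ positions in $[-N,-1]$ are starting positions of $Q$-good subwords of $z$.
\end{proposition}

\begin{proof}
Put $A_1=\max\{2,4/\chi\}$ and $m=\lceil\log|b|/(10A)\rceil$. Apply Proposition~\ref{osc} to both families, with the same small $\delta$ and the same large $L$. Objects belonging to the second family carry primes. We obtain a future $y^*$ and a past $x^*$ which agree with $z$ near the dot. Let $\Phi\in V\otimes V'$ be the polynomial of Lemma~\ref{rank} for $x^*.y^*$.

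For seminorms $S$ on $V$ and $S'$ on $V'$, let $(S\otimes S')(\Phi)$ be the supremum of $|(\varphi\otimes\varphi')(\Phi)|$ over linear functionals with $|\varphi|\le S$ and $|\varphi'|\le S'$. This is monotone and subadditive in each seminorm. For $\omega_u\otimes\omega'_{u'}$ it is the largest mixed difference of $\Phi$ over the two cylinders.

Put $S(i,j)=(S_i\otimes S'_j)(\Phi)$ and $w_{ij}=u_iu'_j$, which is a subword of $z$. Note that $e^{-N}$ and $e^{-km}$ are at most $|b|^{-2}$. So for $t_i,t'_j\ge m$, Lemma~\ref{rank} and properties (c), (d) give
\begin{align}
\Delta[uw_{ij}v]&\le Q^2\theta^{|u|+|v|}S(i,j)+C|b|^{-2},\label{hi}\\
S(i,j)&\le Q^2\Delta[w_{ij}]+C|b|^{-2}\qquad(i\notin I,\ j\notin I').\label{lo}
\end{align}
Here $Q$ is the constant of Proposition~\ref{osc}, and in \eqref{lo} the last indices are excluded. By (N) we may also assume that $\Delta[z[-3m,3m]]\ge|b|^{-2/3}$.

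Let $\xi=\kappa/|b|$, where $\kappa=(4\mathsf v'Q^2e^Q)^{-1}$. Consider the indices $i$ with $m\le t_i\le2m$. There are at least $(m-\delta N)/L$ of them. For the first $j$ with $t'_j\ge m$, the word $w_{ij}$ is a subword of $z[-3m,3m]$. So $S(i,j)>\xi$ by \eqref{up} and \eqref{hi}. For the last $j$, (a) and (b) give $S(i,j)\le Ce^{-\chi N/2}<\xi$.

Let $j(i)$ be the last $j$ with $S(i,j)>\xi$. By (b),
\begin{equation}\label{cross}
\xi<S(i,j)\le2\mathsf v'e^{d'_j}\xi\qquad\text{for }j=j(i).
\end{equation}
Since $S(i+1,j)\le e^{-\chi L}S(i,j)$, at most $2+d'_j/(\chi L)$ indices $i$ have $j(i)=j$. By (d), the number of $i$ with $i\in I$ or $j(i)\in I'$ is therefore at most $(3+1/\chi)\delta N/L$. As $m/N$ is bounded below, a small $\delta$ leaves at least $m/(2L)$ indices with $i\notin I$ and $j(i)\notin I'$.

For these indices put $w=w_{i\,j(i)}$. By \eqref{hi}--\eqref{cross}, $\kappa/(2Q^2)\le|b|\Delta[w]\le1$. With $s=|u|+|v|$, inequalities \eqref{hi} and \eqref{up} also give
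\[
|b|\Delta[uwv]\le\theta^s+C\min\{|b|^{-1},|b|\vartheta_0^s\}\le C\lambda^s .
\]
So $w$ is good for a larger constant $Q$. It starts at $-(t_i+L)$, and these positions are distinct.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Fix $Q\ge1$ and $N$ as in Proposition~\ref{good}, and call $Q$-good words simply good. After conjugation by a positive eigenfunction we may replace $f-P_f\tau$ by $g\in\cF_\vartheta$ with $\cL_g1=1$. The measure $\mu$, viewed on $\Sigma^+$, is then fixed by $\cL_g^*$. We write $g_t$ and $\tau_t$ for Birkhoff sums. The standard inequalities \cite{PP}, for $|\operatorname{Re}s|\le1\le|s|$, are
\begin{equation}\label{LY}
\begin{aligned}
\|\cL^m_{g-s\tau}h\|_\infty&\le e^{Cm|\operatorname{Re}s|}\|h\|_\infty,\\
|\cL^m_{g-s\tau}h|_\vartheta&\le e^{Cm|\operatorname{Re}s|}\big(C|s|\,\|h\|_\infty+\vartheta^m|h|_\vartheta\big).
\end{aligned}
\end{equation}

Let $\|h\|_{\vartheta,b}\le1$, let $t_0$ be the least integer with $|b|\vartheta^{t_0}\le1$, and put $h_t=\cL_{g-ib\tau}^{t_0+t}h$. For $y,y'\in[w]$ and a past $x$ put
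\[
\psi_x(y,y')=\sum_{j\ge1}[\tau((x|j)y)-\tau((x|j)y')].
\]
Then $|\psi_x(y,y')|\le C\vartheta^{|w|}$, and
\begin{equation}\label{psi}
\begin{aligned}
\psi_x(y,y')-\psi_{x'}(y,y')&=\Delta(x,x';y,y'),\\
\psi_{xu}(y,y')&=\tau_{|u|}(uy)-\tau_{|u|}(uy')+\psi_x(uy,uy').
\end{aligned}
\end{equation}

\smallskip
{\it Step 1: majorants.} Put $\kappa_1=1/(100Q)$. Let $\mathcal Q$ be the partition of $\Sigma^+$ into the cylinders of the shortest words with $E\le\kappa_1$. We shall choose a large integer $q$, then a small $\eta_1$, and then
\[
0<\eta\le\min\{\kappa_1/2,\ 1-\lambda,\ \eta_1/q\}.
\]
Define $W_0=1$ and $W_t=(1-\eta1_{\Omega_t})\cL_gW_{t-1}$. Here $\Omega_t=\emptyset$ for $t<q$. For $t\ge q$, $\Omega_t$ is the union of the elements of $\mathcal Q$ on which
\begin{equation}\label{gain}
|h_t|^2\le(1-\eta_1)\cL_g^qW_{t-q}.
\end{equation}
We claim that, for constants $C_1,C_2$ independent of $q$ and $\eta_1$:
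\begin{enumerate}
\item[(i)] $|h_t|^2\le W_t$;
\item[(ii)] $|\log W_t(y)-\log W_t(y')|\le C_1E(w)$ for $y,y'\in[w]$;
\item[(iii)] $|h_t(y)-e^{-ib\psi_x(y,y')}h_t(y')|\le C_2E(w)W_t(y)^{1/2}$ for all $x$ and all $y,y'\in[w]$, provided $E(w)\le Q$.
\end{enumerate}

We use induction on $t$. Outside $\Omega_t$, (i) follows from the Cauchy--Schwarz inequality. On $\Omega_t$ it follows from \eqref{gain}, since $W_t\ge(1-\eta)^q\cL_g^qW_{t-q}$.

If $y,y'\in[w]$ lie in different elements of $\mathcal Q$, then $E(w)>\kappa_1\ge2\eta$. So by \eqref{E} the left side of (ii) is at most $(C_1\lambda+|g|_\vartheta+1)E(w)$. Thus $C_1=(|g|_\vartheta+1)/(1-\lambda)$ works.

For (iii), expand both terms as sums over the letters $a$ preceding $w$, and choose a past $x'$ for each $a$. By \eqref{psi}, the term belonging to $a$ has modulus $e^{g(ay)}$ times
\[
\big|h_{t-1}(ay)-e^{g(ay')-g(ay)}\,e^{ib\Delta(x'a,x;y,y')}\,e^{-ib\psi_{x'}(ay,ay')}\,h_{t-1}(ay')\big| .
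\]
By the induction hypothesis this is at most $(C_2\lambda+C_3)E(w)W_{t-1}(ay)^{1/2}$, where $C_3$ depends only on $g$, $C_1$ and $Q$. Sum over $a$, and use the Cauchy--Schwarz inequality and $\lambda\cL_gW_{t-1}\le W_t$. This gives (iii) as soon as $C_2\lambda+C_3\le C_2\lambda^{1/2}$.

For $t=0$, expand in the same way over words $u$ of length $t_0$. Both $|h(uy)-h(uy')|$ and $|b\psi_{x'}(uy,uy')|$ are $O(\vartheta^{|w|})$, so (iii) holds if $C_2$ is large.

\smallskip
{\it Step 2: for $t\ge q$ and every good word $w$, the cylinder $[w]$ contains an element of $\mathcal Q$ lying in $\Omega_t$.} Choose $x,x'$ and $y,y'\in[w]$ with $1/(2Q)\le|b\Delta(x,x';y,y')|\le1$. For $|u|=q$ and $\xi\in[w]$ put
\[
Y_u(\xi)=e^{-ib\tau_q(u\xi)}h_{t-q}(u\xi),\qquad H_u(\xi)=W_{t-q}(u\xi)^{1/2},\qquad a_u=Y_u/H_u .
\]
Since $E(uw)\le\lambda^qQ$, (i)--(iii) and \eqref{psi} give
\[
|a_{x|q}(\xi)-e^{-ib\psi_x(\xi,\xi')}a_{x|q}(\xi')|\le C\lambda^q\qquad(\xi,\xi'\in[w]),
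\]
and likewise for $x'$. Hence, for $q$ large, the function $\zeta=a_{x|q}\,\overline{a_{x'|q}}$ satisfies
\[
|\zeta(\xi)-e^{-ib\Delta(x,x';\xi,\xi')}\zeta(\xi')|\le\kappa_1\qquad(\xi,\xi'\in[w]).
\]
We have $|1-e^{ib\Delta(x,x';y,y')}|\ge40\kappa_1$. So $|\zeta-1|>10\kappa_1$ at one of the points $y,y'$. The element of $\mathcal Q$ containing that point lies in $[w]$, because $E(w)>\kappa_1$. On this element $|b\Delta|\le\kappa_1$, and hence $|\zeta-1|\ge8\kappa_1$.

The weights $p_u=e^{g_q(u\xi)}\ge p_0^q$ add up to one, and $h_t=\sum p_uY_u$. Therefore
\[
\cL_g^qW_{t-q}-|h_t|^2=\sum_up_u(H_u^2-|Y_u|^2)+\tfrac12\sum_{u,u'}p_up_{u'}|Y_u-Y_{u'}|^2 .
\]
Suppose that \eqref{gain} fails at $\xi$, and put $H=\max_uH_u(\xi)$. Then all the numbers $H_u^2-|Y_u|^2$ and $|Y_u-Y_{u'}|^2$ are at most $\eta_1p_0^{-2q}H^2$. If $\eta_1$ is small in terms of $q$ and $Q$, it follows that all $H_u/H$ are close to $1$ and all $Y_u/H$ are close to one complex number of modulus $1$. Then $|\zeta(\xi)-1|<\kappa_1$. So \eqref{gain} holds on the whole element.

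\smallskip
{\it Step 3: decay in $L^2$.} Put $T=N+q$. By (i) and the invariance of $\mu$,
\[
\int|h_T|^2\,d\mu\le\int W_T\,d\mu=\int\prod_{i=0}^{T-1}\big(1-\eta1_{\Omega_{T-i}}(\sigma^iy)\big)\,d\mu(y).
\]
Good words have $1/Q\le E\le Q$. By \eqref{E}, only boundedly many good subwords of $y$ can share a starting position, or an end position. Also, the elements of $\mathcal Q$ inside a good cylinder $[w]$ have length at most $|w|+q_1$, for a constant $q_1$.

Read $y$ from left to right. Declare a {\it trial} whenever a good subword starting at some $i\in[0,N-1]$ has just ended and at least $q_1$ letters have been read since the previous trial. Take the least such $i$, and call the trial a success if $\sigma^iy\in\Omega_{T-i}$. The outcome is decided by the next $q_1$ letters. By Step~2 and the Gibbs property, the conditional probability of success is bounded below.

By Proposition~\ref{good}, there are at least $cN$ trials outside a set of exponentially small measure. By Azuma's inequality, there are at least $c'N$ successes outside another such set. Each $i$ is used boundedly often. Hence $\int|h_T|^2d\mu\le e^{-c''N}$ for large $|b|$.

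\smallskip
{\it Step 4: conclusion.} By \eqref{LY}, $|h_T|_\vartheta\le C|b|$. The spectral gap of $\cL_g$ gives $\rho_0<1$ with
\[
\|h_{T+m}\|_\infty\le\|\cL_g^m|h_T|\|_\infty\le\int|h_T|\,d\mu+C\rho_0^m|b| .
\]
Take $m$ to be a large multiple of $\log|b|$, and apply \eqref{LY} for another $m$ steps. We obtain $\kappa,A_2>0$ such that, with $m_1=\lceil A_2\log|b|\rceil$,
\[
\|\cL_{g-ib'\tau}^{m_1}\|_{\vartheta,b}\le|b|^{-2\kappa}\qquad(|b'-b|\le1).
\]

The operator $\cL^{m_1}_{g-s\tau}$ is holomorphic in $s$. By \eqref{LY}, its norm is at most $|b|^{C}$ for $|s-ib|\le1$. Apply the two-constants theorem in the two halves of this disc. It gives $a_0>0$, independent of $b$, such that the norm is at most $|b|^{-\kappa}$ for $s=a+ib$ with $|a|\le a_0$. Hence, for all $m$,
\[
\|\cL^m_{g-(a+ib)\tau}\|_{\vartheta,b}\le Ce^{Ca_0m_1}|b|^{-\kappa\lfloor m/m_1\rfloor}.
\]
Given $\varepsilon>0$, decrease $\kappa$ and $a_0$. The right side is then at most $C|b|^\varepsilon\rho^m$ for some $\rho<1$ independent of $b$. \qed

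\medskip
\noindent{\it Proof of Theorem~\ref{A}.} By Proposition~\ref{pos}, (N) holds for every Gibbs measure. Apply Theorem~\ref{B}. \qed

\medskip
For weak-mixing flows, the passage from eventual contraction to the statements below is standard. Part (a) is the argument of Pollicott and Sharp \cite{PoS}, and part (b) is that of Dolgopyat \cite{D}. See \cite{St4,St5} for their use with the norms $\|\cdot\|_{\vartheta,b}$.

\begin{corollary}\label{cor}
Let $\phi_t$ be as in Theorem~\ref{A} or Theorem~\ref{C}, and let $h_T$ be its topological entropy on the basic set.

{\rm(a)} For some $c<h_T$, the Ruelle zeta function extends to $\operatorname{Re}s>c$ without zeros or poles, apart from a simple pole at $h_T$. The number of primitive closed orbits of period at most $t$ is $\operatorname{li}(e^{h_Tt})+O(e^{c't})$ for some $c'<h_T$.

{\rm(b)} The equilibrium state of every H\"older potential has exponential decay of correlations for H\"older observables.
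\end{corollary}

\section{Anosov flows}

Let $\phi_t$ be as in Theorem~\ref{C}. It is weak-mixing, since otherwise it would be a constant-time suspension \cite{Pl}. Let $\alpha$ be the continuous invariant $1$-form which equals $1$ on the generator and vanishes on $E^s\oplus E^u$.

In a flow box $(\xi,t)$ over a cross-section, $\alpha=dt-\beta$, where $\beta$ is a $1$-form in $\xi$. The weak stable and unstable foliations cut the section in two transverse foliations. Their leaves are uniformly $C^\infty$, and so is the pull-back of $\beta$ to each leaf. Up to sign, the temporal distance is the integral of $\beta$ around a quadrilateral formed by these leaves.

Journ\'e's lemma \cite{J} says that a function which is uniformly $C^{j,\upsilon}$, $0<\upsilon<1$, along the leaves of two such foliations is $C^{j,\upsilon}$. We also need an approximate version, which we prove by a Campanato type iteration.

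\begin{lemma}\label{J}
Consider two uniformly transverse foliations of complementary dimensions in the unit ball, with $C^{k+1}$-bounded leaves and continuous tangent planes. Suppose that $|\Theta|\le1$, and that on each leaf of either foliation $\Theta$ is within $\varepsilon$ of a function of $C^{k+1}$ norm at most $1$. Then for each $\rho\le1$ there is a polynomial $P$ of degree at most $k$, with coefficients bounded by $C$, such that
\[
|\Theta-P|\le C(\rho^k+\varepsilon)\quad\text{on }B(0,\rho).
\]
The constant $C$ depends only on $k$, the dimension, the stated bounds and the modulus of continuity of the tangent planes.
\end{lemma}

\begin{proof}
We first claim that there are $\lambda,\eta\in(0,1)$ with the following property. Suppose that the leaves are $\eta$-close in $C^1$ to two uniformly transverse families of parallel planes, that $|\Theta|\le1$, and that on each leaf $\Theta$ is within $\eta$ of a polynomial of degree at most $k$ in the coordinates of the corresponding plane. Then on $B(0,\lambda)$ the function $\Theta$ is within $\lambda^{k+1/2}$ of a polynomial of degree at most $k$.

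Indeed, consider a sequence of such functions with $\eta\to0$. Nearby points are joined by two short leaf segments, so the sequence is asymptotically equicontinuous on a fixed smaller ball. Any limit is a polynomial of degree at most $k$ on each plane of both families. It is therefore a polynomial of degree at most $2k$ with bounded coefficients. Truncation to degree $k$ costs $C\lambda^{k+1}$ on $B(0,\lambda)$. Choosing $\lambda$ and then $\eta$ proves the claim.

Fix a large $j_0$, and put $P_{j_0}=0$ and $\delta_j=\lambda^{(j-j_0)(k+1/2)}$. Suppose that $|\Theta-P_j|\le\delta_j$ on $B(0,\lambda^j)$, and that $P_j$ has coefficients at most $C\delta_0$, with $C$ independent of $j_0$. On each leaf in this ball, $\Theta-P_j$ is within $\varepsilon+C\delta_0\lambda^{j(k+1)}=\varepsilon+C\lambda^{j/2}\delta_j$ of a polynomial of degree at most $k$.

As long as $\varepsilon\le\eta\delta_j/2$, the claim applies to $(\Theta-P_j)/\delta_j$ on the rescaled ball, and it yields $P_{j+1}$. The coefficients change by at most $C\delta_0\lambda^{j/2}$, which is summable. Stop when $\varepsilon>\eta\delta_j/2$ or $\lambda^{j+1}<\rho$. For $\rho>\lambda^{j_0}$ take $P=0$.
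\end{proof}

Given $k$, call a ball $B(p,\rho)$ in a cross-section {\it flat} if all quadrilaterals in it have temporal distance at most $\rho^k$ in modulus.

\begin{lemma}\label{smooth}
Let $k$ be sufficiently large. If there are flat balls of arbitrarily small radius, then $\alpha$ is $C^2$, and $|d\alpha(p)|\le C\rho^{k/4-4}$ for every small flat ball $B(p,\rho)$.
\end{lemma}

\begin{proof}
Let $B(p,\rho)$ be flat. On $B(p,c\rho)$, define $\Theta^u$ by integrating $\beta$ from $p$ first along a stable leaf and then along an unstable leaf. Define $\Theta^s$ using the opposite order. Then $|\Theta^u-\Theta^s|\le\rho^k$. Moreover $d\Theta^u=\beta$ on unstable leaves and $d\Theta^s=\beta$ on stable leaves.

Rescale $B(p,c\rho)$ to the unit ball and apply Lemma~\ref{J}. We get a polynomial $P$ with $\|P\|_{C^j}\le C\rho^{-j}$ on $B(p,c\rho)$, such that $\Theta^u$ and $\Theta^s$ are within $C\rho^k$ of $P$ on $B(p,\rho^2)$. Interpolating between $C^0$ and $C^2$ along the leaves of both foliations gives
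\begin{equation}\label{closed}
|\beta-dP|\le C\rho^{k/2-2}\quad\text{on }B(p,\rho^2/2).
\end{equation}

Choose an adapted metric and constants $\theta<1<\Gamma$ with $\|D\phi_t|E^s\|\le\theta^t$ and $\|D\phi_{\pm t}\|\le\Gamma^t$ for $t\ge0$. Let $W(q)$ be the strong stable disc of a fixed small radius about $q$. Let $a$ be a section of the cotangent bundle of the ambient manifold over $W(q)$. On $W(\phi_{-t}q)$ the chain rule gives
\[
\|\phi_t^*a\|_{C^r}\le C(\Gamma\theta^r)^t\|a\|_{C^r}+C_t\|a\|_{C^{r-1}}.
\]
By interpolation, for every large $r$ there is $t_1$ such that
\begin{equation}\label{LY2}
\|\phi_{t_1}^*a\|_{C^r}\le\theta^{3rt_1/4}\|a\|_{C^r}+C\|a\|_{C^0}.
\end{equation}
Fix a large $r$ depending only on the flow, and assume that $k$ is large compared with it.

Let $T$ be the least multiple of $t_1$ with $\theta^T\le c\rho^2$, where $c$ is small. For $t\ge T$, let $a_t$ be the section $\phi_t^*(dt-dP)$ over $W(\phi_{-t}p)$, where $dt$ is the form in the flow box. By \eqref{closed} and the invariance of $\alpha$,
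\[
|a_t-\alpha|\le C\Gamma^{2T}\rho^{k/2-2}\le\rho\qquad(T\le t\le2T).
\]
As in \eqref{Fw}, we have $\|a_T\|_{C^r}\le C\Gamma^T\rho^{-r-1}$. Iterating \eqref{LY2} and using $\rho^{-1}\le\theta^{-T/2}$, we obtain
\[
\|a_{2T}\|_{C^r}\le C\,\theta^{3rT/4-(r+1)T/2}\,\Gamma^T+C\le C .
\]
Letting $\rho\to0$ along flat balls, we find a stable disc on which $\alpha$ is $C^{r-1}$.

This disc contains an interior point $q$ with dense backward orbit. Apply \eqref{LY2}, with $r-1$ in place of $r$, to $\alpha$ itself. It shows that $\alpha$ is uniformly $C^{r-1}$ on the discs $W(\phi_{-t}q)$ for large $t$. By density and continuity, $\alpha$ is uniformly $C^{r-2}$ on all stable discs. Reversing time gives the same on unstable discs. By Journ\'e's lemma $\beta$, and hence $\alpha$, is $C^2$.

Finally, $\beta-dP$ has second derivatives $O(\rho^{-3})$ on $B(p,\rho^2/2)$. Interpolation with \eqref{closed} gives $|d\alpha(p)|=|d(\beta-dP)(p)|\le C\rho^{k/4-4}$.
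\end{proof}

\noindent{\it Proof of Theorem~\ref{C}.}
There is $A_3\ge1$ such that for every long word $w$, the set of points coded by sequences beginning with $w$ contains a ball $B(p,\rho)$ with $\rho=e^{-A_3|w|}$. To see this, choose $p$ with stable coordinate well inside the first rectangle of $w$, and such that $\cP^{|w|-1}p$ has unstable coordinate well inside the last. Then use the Markov property and the Lipschitz bound for $\cP$.

Fix a large $k$. If $\Delta[w]<e^{-kA_3|w|}$, the ball just found is flat. If this happens for only finitely many words, then (N) holds.

Otherwise $\alpha$ is $C^2$ by Lemma~\ref{smooth}. Since $\ker\alpha$ is not integrable, $d\alpha\not\equiv0$. So there are a word $v$ and $c>0$ such that every orbit segment coded by $v$ contains a point where $|d\alpha|\ge c$.

Suppose that $\Delta[w]<e^{-kA_3|w|}$. By Lemma~\ref{smooth} and the invariance of $d\alpha$, along the orbit segment of $p$ coded by $w$ we have
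\[
|d\alpha|\le C\,\Gamma^{2|w|\max\tau}e^{-(k/4-4)A_3|w|}.
\]
For $k$ large this is less than $c$ for all long $w$, and then $w$ does not contain $v$. For any Gibbs measure, the words of length $m$ avoiding $v$ have total measure exponentially small in $m$. This proves (N), and Theorem~\ref{B} gives the remaining assertion. \qed

\end{document}
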